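\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\Ls}{\mathbb{L}}
\newcommand{\m}{\mathsf}
\newcommand{\lb}{\llbracket}
\newcommand{\rb}{\rrbracket}
\newcommand{\e}{\varepsilon}
\newcommand{\all}{^{\mathrm{all}}}

\title{The semi-infinite Ising model in the partial wetting regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ising model on a half-space of $\Z^d$, $d\ge3$, with the minus phase in the bulk and a wall that favors plus spins. Fr\"ohlich and Pfister characterized partial wetting by a strict inequality between free energies. We prove that throughout this regime, and at every subcritical temperature, the wetting layer is microscopic. Its height has exponential tails, the state approaches the minus phase exponentially fast away from the wall, and the adsorption is finite. We also prove that thick films between opposing walls are spontaneously magnetized in the whole partial wetting regime, as predicted by Parry and Evans.
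\end{abstract}

\maketitle

\section{Introduction}

When one of two coexisting phases is placed against a wall that prefers the other, a layer of the preferred phase forms along the wall. The standard microscopic model for this phenomenon is the semi-infinite Ising model. Its wetting transition was computed exactly in the plane by Abraham \cite{Abr80}, and Fr\"ohlich and Pfister \cite{FP87a,FP87b} developed a thermodynamic theory in all dimensions. In that theory, \emph{partial wetting} means that the wall free energy is strictly smaller than the surface tension. This inequality is expected to force the interface to stick to the wall, making only small excursions (see \cite[Section 4.2]{BIV00}). In dimensions $d\ge3$, to our knowledge, this picture has been justified only by low-temperature methods. In this paper we prove it at every temperature below the critical one, and for every wall field below the wetting point.

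\subsection{The model and the main results}
Fix $d\ge3$ and an inverse temperature $\beta>\beta_c(d)$. Let $\mu^-$ be the minus phase of the Ising model on $\Z^d$ and let $m^*=-\mu^-(\sigma_0)>0$. We refer to $\{x:x_d=z\}$ as \emph{level} $z$, and we set $\Hs=\Z^{d-1}\times\Z_{>0}$. Given a wall coupling $\kappa\ge0$ and a wall field $h\ge0$, consider spins $\sigma\in\{\pm1\}^{\Hs}$ with formal weight
\begin{align}\label{eq:wt}
\exp\Big(\sum_{e=\{x,y\}}J_e\sigma_x\sigma_y+h\sum_{x_d=1}\sigma_x\Big),\qquad
J_e=\begin{cases}\kappa&\text{if $e$ lies in level $1$,}\\ \beta&\text{otherwise,}\end{cases}
\end{align}
where $e$ runs over nearest-neighbor edges. For finite $\Lambda\subset\Hs$, let $\mu^\pm_{\Lambda,h}$ be the Gibbs measure with all spins of $\Hs\setminus\Lambda$ equal to $\pm1$, and let $\mu_h^\pm$ be its limit as $\Lambda\uparrow\Hs$. Write $m^\pm(h)$ for the magnetization of $\mu_h^\pm$ on level $1$.

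By \cite{FP87b}, the function $m^+-m^-$ is nonnegative and nonincreasing on $[0,\infty)$, and it vanishes at $h$ exactly when $\mu^+_h=\mu^-_h$. Define
\begin{align}\label{eq:def}
h_w:=\sup\{h\ge0:m^+(h)>m^-(h)\},\qquad \Delta(h):=\int_0^h\big(m^+(s)-m^-(s)\big)\,ds,
\end{align}
and set
\[
\gamma=\gamma(h):=\Delta(\infty)-\Delta(h).
\]
Then $\gamma>0$ if and only if $h<h_w$, which is the partial wetting regime. In the language of \cite{FP87b}, $\Delta(h)$ is the wall free energy and $\Delta(\infty)$ is the surface tension of a horizontal interface. Thus $\gamma$ is the cost per unit area of detaching the interface from the wall.

The wetting layer should not be defined through connected sets of plus spins, because these can percolate in the minus phase itself \cite{ABL87}. We use the Edwards--Sokal coupling \cite{ES88} instead. Given $\sigma$, each edge $e$ whose two spins agree is declared \emph{open} with probability $1-e^{-2J_e}$, independently, and all other edges are closed. We use the same symbol for a spin measure and for this extension of it. The \emph{wetting layer} is
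\[
\mathcal W:=\{x\in\Hs:\sigma_x=+1\text{ and an open path joins $x$ to level }1\}.
\]
In the three theorems below, the constants $C,c>0$ depend only on $d$ and $\beta$.

\begin{theorem}[Microscopic wetting layer]\label{t:layer}
Fix $\kappa\ge0$ and $h\in[0,h_w)$. For every $x\in\Hs$ with $x_d\ge C\gamma^{-d^2}$,
\[
\mu_h^-(x\in\mathcal W)\le Ce^{-c\gamma x_d}.
\]
The same bound holds under $\mu^-_{\Lambda,h}$ for every finite $\Lambda\subset\Hs$.
\end{theorem}

By a union bound, the highest point of $\mathcal W$ in a box of side $N$ has height $O(\log N)$ with high probability. The decay in $x_d$ cannot be faster than exponential, since a vertical open path of plus spins has a bounded cost per step. Our second result describes the state above the layer.

\begin{theorem}[Convergence to the bulk phase]\label{t:bulk}
Fix $\kappa\ge0$ and $h\in[0,h_w)$. For $x_d\ge C\gamma^{-d^2}$, the laws under $\mu_h^-$ and $\mu^-$ of the spins in $\{y:\|y-x\|_\infty\le x_d/2\}$ are within total variation distance $Ce^{-c\gamma x_d}$. Moreover the adsorption is finite:
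\begin{align}\label{eq:ads}
\sum_{z\ge1}\big|\mu_h^-(\sigma_{ze_d})+m^*\big|\le C\gamma^{-d^2}.
\end{align}
\end{theorem}

\begin{remark}
For $h>h_w$ we have $\mu_h^-(\sigma_x)=\mu_h^+(\sigma_x)\ge0$ by Griffiths' inequality, so the sum in \eqref{eq:ads} diverges. Hence the wetting point defined by free energies coincides with the one defined by the thickness of the layer. We make no assumption on the order of the transition or on the rigidity of the free interface.
\end{remark}

We next consider the film $\Z^{d-1}\times\{1,\ldots,L\}$ with opposing walls. Edges lying in level $1$ or in level $L$ have coupling $\kappa$, and all others have coupling $\beta$. The field is $+h$ on level $1$ and $-h$ on level $L$. Let $\nu^\pm_{\Lambda,L}$ and $\nu_L^\pm$ be the finite- and infinite-volume states with $\pm$ boundary conditions. Turning the film upside down and flipping all spins exchanges $\nu_L^+$ and $\nu_L^-$. So the spontaneous magnetization per unit area is
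\[
M_L:=\sum_{z=1}^L\nu_L^+(\sigma_{ze_d})=-\sum_{z=1}^L\nu_L^-(\sigma_{ze_d}).
\]
Parry and Evans \cite{PE90} predicted that phase coexistence in a thick film of this kind is governed by the wetting transition. Under partial wetting there should be two phases, with the interface bound to one wall or to the other.

\begin{theorem}[Films with opposing walls]\label{t:film}
Fix $\kappa\ge0$.
\begin{enumerate}
\item[(a)] If $h\in[0,h_w)$, then $|M_L-m^*L|\le C\gamma^{-d^2}$ for all large $L$. In particular $\nu_L^+\ne\nu_L^-$ for all large $L$.
\item[(b)] If $h>h_w$, then $m^*L-M_L\to\infty$ as $L\to\infty$.
\end{enumerate}
\end{theorem}

The substance of the theorem is part (a). Part (b) is a soft converse.

\subsection{Proof ideas}
We work in the film, with periodic horizontal boundary conditions and cross-section of area $A$. The half-space results then follow by monotonicity. In the film, the open edges form a random-cluster model conditioned not to connect the two walls. Without this conditioning, Pisztora's coarse graining shows that boxes of a large side $K$ are rarely bad. Our goal is to keep this conclusion under the conditioning, whose probability is exponentially small in $A$.

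\subsubsection{The separation of two costs}
The chessboard estimate reduces the question to events that fill whole layers with bad boxes. A direct bound is then useless: the conditioning costs order $K^{d-1}$ per column, while coarse graining gains only order $K$ per bad box. There is a real obstruction here, since a free interface does create a layer of bad boxes.

We therefore record the phase at one level near the bottom and at one level near the top. If the two phases agree, the disconnection takes place next to a wall. It then accounts for the whole cost of the conditioning, and an event in the middle of the film keeps its unconditioned probability. If the phases disagree, the disconnection takes place in the bulk. It then hardly depends on the strength of the walls (Proposition \ref{p:dec}), so it pays the full surface tension, which is $\gamma$ more per unit area than necessary.

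\subsubsection{Removing the entropy}
Different columns may choose different levels and phases. We apply the chessboard estimate a second time, with much wider columns, so that this choice has negligible entropy per unit area. Interpolating between our bounds shows that an event of unconditioned probability $q$ has conditioned probability roughly at most $q^\theta$, with $\theta$ of order $\gamma$ (Proposition \ref{p:key}). Taking $K$ to be a large multiple of $1/\gamma$ absorbs this loss in the exponent.

\subsubsection{Localization}
A Peierls argument now shows that the middle of the film has a single sign, and that long open paths of the other sign are exponentially unlikely. The Gibbs property and mixing in the bulk then identify the local law.

\subsection{Related works and future directions}
For $d=2$, wetting is understood in detail through the exact solution and duality \cite{Abr80,PV96}. For $d\ge3$, besides \cite{FP87a,FP87b}, there are low-temperature results such as the layering transitions of Basuev \cite{Bas07}. Bodineau, Ioffe and Velenik \cite{BIV01} derived the macroscopic shape of a droplet on the wall by coarse graining, and they point out that their $L^1$ method gives no microscopic control of interfaces. Recently Ge, Li, Mei and Xia \cite{GLMX26} proved off-critical exponential decay of truncated correlations for the semi-infinite model with no wall field. In that setting the wall does not compete with the bulk.

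The work closest to ours is that of Velenik \cite{Vel09}. He used reflection positivity to prove pathwise localization in the whole partial wetting regime for effective interface models of gradient type. For the Solid-on-Solid model at low temperature, see \cite{ADM11,Lac18}. These models come with a height function and have no bulk fluctuations. The main new ingredient needed for the Ising model is Proposition \ref{p:key}. Horizontal reflections were applied to interfaces of spin systems by Shlosman and Vignaud \cite{SV07}. Our use of coarse graining, and of closing a few edges to create an exact disconnection, follows the proofs of the Wulff construction \cite{Bod99,CP00}.

Three questions are left open. We do not treat $h=h_w$. We do not expect the power of $\gamma$ in our bounds to be optimal. Finally, for $h>h_w$ the Parry--Evans picture suggests the stronger statement $M_L=o(L)$, which we do not prove. For height functions between hard walls, a result of that kind is in \cite{MP26}.

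\subsection*{Outline}
Section \ref{s:tools} collects the inputs. Section \ref{s:dec} shows that the walls have little influence on the unconditioned measure in the bulk. Section \ref{s:key} proves the Peierls bound for the conditioned measure, and Section \ref{s:main} deduces the theorems. Appendix \ref{s:app} contains two lemmas on site percolation in a slab.

\subsection*{Notation}
We write $\lb a,b\rb=[a,b]\cap\Z$. Distances and diameters are in the $\ell^\infty$ norm. The cube of radius $k$ around $x$ is $B_k(x)$, its sites at distance exactly $k$ from $x$ form $\partial B_k(x)$, and $B_k=B_k(0)$. Events are denoted by $\m A,\m B,\ldots$. The constants $C\ge1$ and $c>0$ depend only on $d$ and $\beta$, and may change from line to line.

\section{Basic framework and tools}\label{s:tools}

We use the following standard facts \cite{Gri06}. The random-cluster measure on a finite graph has edge parameters $1-e^{-2J_e}$ and cluster weight $2$. It has the domain Markov property and is increasing in its boundary condition. An edge of coupling $\beta$ is closed with conditional probability at least $e^{-2\beta}$. Hence, if an event $\m A$ does not depend on a set $Y$ of such edges, any such measure $\phi$ satisfies
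\begin{align}\label{eq:close}
\phi(\m A)\le e^{2\beta|Y|}\,\phi(\m A\cap\{\text{all edges of $Y$ are closed}\}).
\end{align}

\subsection{Coarse graining and mixing in the bulk}
Let $\phi^\xi_B$ be the random-cluster measure on a cube $B$ with couplings $\beta$ and boundary condition $\xi$. Let $\phi_\infty$ be the infinite-volume measure on $\Z^d$, which is unique.

\begin{theorem}\label{t:in}
The following hold for all $k\ge1$.
\begin{enumerate}
\item[(a)] \textup{(\cite{Pis96,Bod05}; see \cite[Section 3.1]{DGR20})} For every $\xi$, with $\phi^\xi_{B_{2k}}$-probability at least $1-Ce^{-ck}$, the configuration in $B_k$ has a cluster that touches all faces of $B_k$ and contains every open path in $B_k$ of diameter at least $k$.
\item[(b)] \textup{(\cite[Corollary 1.4]{DGR20})} If $\m A$ depends on the edges of $B_k$ and $\m B$ on the edges not in $B_{2k}$, then $|\phi_\infty(\m A\cap\m B)-\phi_\infty(\m A)\phi_\infty(\m B)|\le Ce^{-ck}\phi_\infty(\m A)\phi_\infty(\m B)$.
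\item[(c)] \textup{(see \cite[Sections 1.2 and 2.1]{DGR20})} $0\le\phi_\infty(0\leftrightarrow\partial B_k)-m^*\le Ce^{-ck}$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{d:good}
A site $x$ is \emph{$k$-long} if an open path joins it to $\partial B_k(x)$. A site $v$ is \emph{$k$-good} if every face of $B_k(v)$ contains a $k$-long site, and all $k$-long sites of $B_k(v)$ are connected to each other inside $B_{2k}(v)$. Otherwise $v$ is \emph{$k$-bad}. The \emph{sign} of a $k$-good site $v$ is the common spin of the $k$-long sites of $B_k(v)$.
\end{definition}

Whether $v$ is $k$-good depends only on the edges of $B_{2k}(v)$. For $1\le j\le k$, one face of $B_k(v)$ lies in $B_k(v+je_i)$. Therefore
\begin{align}\label{eq:sign}
\text{if $v$ and $v+je_i$ are both $k$-good, they have the same sign.}
\end{align}

\begin{lemma}\label{l:bulk}
For all $k\ge1$ and all boundary conditions $\xi$:
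\begin{enumerate}
\item[(a)] $\phi^\xi_{B_{3k}}(0\text{ is $k$-bad})\le Ce^{-ck}$;
\item[(b)] the restrictions of $\phi^\xi_{B_{2k}}$ and $\phi_\infty$ to $B_k$ are within total variation distance $Ce^{-ck}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By a union bound, we may assume that each cube $B_k(u)$, $u\in B_k$, has a cluster $\mathcal K_u$ as in Theorem \ref{t:in}(a). If $u'=u+e_i$, then $\mathcal K_u$ contains a path of diameter at least $k$ inside $B_k(u')$, so it meets $\mathcal K_{u'}$. Hence all the $\mathcal K_u$ are connected inside $B_{2k}$. A $k$-long site $u\in B_k$ belongs to $\mathcal K_u$. Every site of $\mathcal K_0$ is $k$-long, and $\mathcal K_0$ touches all faces of $B_k$. So $0$ is $k$-good.

(b) In Theorem \ref{t:in}(b), let $\m B$ be the event that the edges of $B_{2k+1}$ not in $B_{2k}$ are all closed, and then the event that they are all open. This shows that the free and wired measures on $B_{2k}$ give each edge of $B_k$ the same probability up to $Ce^{-ck}$. Both $\phi^\xi_{B_{2k}}$ and $\phi_\infty$ lie between these two measures. A monotone coupling and a union bound over the edges finish the proof.
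\end{proof}

\subsection{The periodic film and the chessboard estimate}
Consider the film on $(\Z/N\Z)^{d-1}\times\lb1,L\rb$, with $L\ge3$, and set $A=N^{d-1}$. We represent the fields by two extra vertices. The vertex $g_+$ has spin $+1$ and is joined to each site of level $1$. The vertex $g_-$ has spin $-1$ and is joined to each site of level $L$. These edges have coupling $h$.

Let $\Pr_N$ be the joint law of spins and edges. Let $\phi$ be the random-cluster measure on the same graph, with $g_+$ and $g_-$ distinct vertices, and put
\[
\m D:=\{g_+\not\leftrightarrow g_-\}.
\]
Under $\Pr_N$ the edges have law $\phi(\,\cdot\mid\m D)$.

Suppose $N/\ell$ is an even integer. The \emph{columns of width $\ell$} are the translates of $\lb0,\ell\rb^{d-1}\times\lb1,L\rb$ by $\ell\Z^{d-1}$. A \emph{column event} is an event that depends on the spins and edges of the column at the origin and is invariant under the reflections $x_i\mapsto\ell-x_i$, $i<d$. For a column event $\m A$, let $\m A\all$ be the event that its translate occurs in every column.

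Given the variables in the hyperplanes $\{x_i=0\}$ and $\{x_i=N/2\}$, where $i<d$, the two halves of the film are independent and are mirror images in law. So $\Pr_N$ is reflection positive, and the following applies.

\begin{theorem}[Chessboard estimate, \cite{FILS78}; see {\cite[Theorem 5.8]{Bis09}}]\label{t:chess}
For column events $\m A_t$ indexed by distinct columns $t$ of width $\ell$,
\[
\Pr_N(\m A_t\text{ occurs in column $t$, for each }t)\le\prod_t\Pr_N(\m A_t\all)^{\ell^{d-1}/A}.
\]
\end{theorem}

If column events $\m A_1,\ldots,\m A_r$ cover the sample space, we may sum this estimate over the choice of one index in each column. For every column event $\m E$ this gives
\begin{align}\label{eq:sub}
\Pr_N(\m E\all)\le r^{A/\ell^{d-1}}\max_i\Pr_N(\m E\all\cap\m A_i\all).
\end{align}

\subsection{The wall free energy}
Let $\phi_{s,L}$ be obtained from $\phi$ by giving coupling $s$ to the edges at $g_+$, and coupling $\beta$ to the edges at $g_-$ and to those lying in level $L$. Thus $g_-$ now acts as a frozen level $L+1$.

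\begin{lemma}\label{l:wall}
For $s\ge0$, the limit $\Delta_L(s):=-\lim_{N\to\infty}A^{-1}\log\phi_{s,L}(\m D)$ exists, and $\Delta_L(s)\to\Delta(s)$ as $L\to\infty$. Moreover $\gamma\le2\beta$, and
\begin{align}\label{eq:D}
\phi(\m D)\ge e^{-2\beta A},\qquad\phi(\m D)\ge\phi_{h,L-1}(\m D).
\end{align}
\end{lemma}

\begin{proof}
Let $Z^\pm(s)$ be the Ising partition function with the couplings of $\phi_{s,L}$, spin $+1$ at $g_+$ and spin $\pm1$ at $g_-$. Then $\phi_{s,L}(\m D)=2Z^-/(Z^++Z^-)$, which lies between $Z^-/Z^+$ and $2Z^-/Z^+$.

Replace the periodic boundary condition in $Z^\pm$ by the $\pm$ one. For fixed $L$, this changes $\log Z^\pm$ by $O(N^{d-2})$. We have $Z^+(0)=Z^-(0)$, and $A^{-1}\partial_s\log Z^\pm$ is the average magnetization on level $1$. By monotonicity in the volume, this average converges as $N\to\infty$, and its limit converges to $m^\pm(s)$ as $L\to\infty$. Integrating in $s$ proves the first claim.

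Closing all edges between levels $1$ and $2$ produces $\m D$. This gives the first bound in \eqref{eq:D}. It also gives $\Delta_L\le2\beta$, and hence $\gamma\le2\beta$. Finally, $\m D$ contains the decreasing event that $g_+$ is not connected to level $L$. Wiring level $L$ lowers the probability of this event to $\phi_{h,L-1}(\m D)$.
\end{proof}

\section{Controlling the influence of the walls}\label{s:dec}

In this section we show that changing the walls has little effect, per unit area, on the probability of an event in the bulk. The event may be arbitrarily unlikely.

\begin{proposition}\label{p:dec}
Let $R\ge C$ be even, and let $N\ge R$, $L\ge4R$ and $s\ge0$. If $\m E$ depends only on the edges within levels $\lb R,L+1-R\rb$, then
\[
\phi(\m E)\le\exp\big(CAR^{-1/2}\big)\,\phi_{s,L}(\m E).
\]
\end{proposition}

\begin{proof}
We may assume that $\m E$ is nonempty. We proceed in three steps.

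\smallskip\noindent\textbf{Step 1.}
Let $\Pi$ be the union of levels $R/2$ and $L+1-R/2$. Call an edge \emph{inner} if it has an endpoint strictly between these levels, and \emph{outer} otherwise. The clusters of open outer edges induce a partition $\xi$ of $\Pi$, with $|\xi|$ classes. Under both $\phi$ and $\phi_{s,L}$, the conditional probability of $\m E$ given the outer edges is the same positive function of $\xi$. Write it as $e^{F(\xi)}$.

Put $\psi_1=\phi(\,\cdot\mid\m E)$ and $\psi_2=\phi_{s,L}$. Then $\psi_1(e^{-F})=1/\phi(\m E)$ and $\psi_2(e^F)=\phi_{s,L}(\m E)$. By Jensen's inequality,
\begin{align}\label{eq:jen}
\log\phi(\m E)-\log\phi_{s,L}(\m E)\le\psi_1(F)-\psi_2(F).
\end{align}

\noindent\textbf{Step 2.}
Suppose $\xi'$ refines $\xi$. Replacing the boundary condition $\xi$ by $\xi'$ raises the cluster count of any inner configuration by a number between $0$ and $|\xi'|-|\xi|$. Hence
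\[
|F(\xi)-F(\xi')|\le(|\xi'|-|\xi|)\log2.
\]
Call the slabs of levels $\lb2,R-1\rb$ and $\lb L+2-R,L-1\rb$ the \emph{buffers}. Let $\psi_0$ be the free random-cluster measure on the buffers, with all other edges closed. The event $\m E$ does not depend on the edges of the buffers. So under each of $\psi_0,\psi_1,\psi_2$, these edges have a random-cluster law given all the others. In particular $\psi_1$ and $\psi_2$ dominate $\psi_0$, and a monotone coupling gives
\begin{align}\label{eq:lip}
|\psi_i(F)-\psi_0(F)|\le\big(\psi_0(|\xi|)-\psi_i(|\xi|)\big)\log2,\qquad i=1,2.
\end{align}

\noindent\textbf{Step 3.}
It remains to show that the three numbers $\psi_i(|\xi|)$ agree up to $CAR^{-1/2}$. Set $u=\lfloor R/8\rfloor$ and $k=\lfloor\sqrt R\rfloor$. The variable $|\xi|$ counts the outer clusters that meet $\Pi$, and we divide these into three groups. All cubes used below lie in the buffers.

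First, the number of clusters of diameter less than $u$ is $\sum_{x\in\Pi}f_x$. Here $f_x=|\mathcal C_x\cap\Pi|^{-1}$ if the outer cluster $\mathcal C_x$ of $x$ has diameter less than $u$, and $f_x=0$ otherwise. Since $f_x\in[0,1]$ depends only on $B_u(x)$, Lemma \ref{l:bulk}(b) shows that the three means of this sum agree up to $CAe^{-cu}$.

Second, consider the remaining clusters that stay at distance less than $2k$ from $\Pi$. Each has at least $u$ sites, and together they occupy at most $4kA$ sites. So there are at most $4kA/u\le CAR^{-1/2}$ of them.

Third, every other cluster contains a $k$-long site on one of the two outer levels at distance $2k$ from $\Pi$. Cover these levels by at most $CAk^{1-d}$ cubes $B_k(v)$ centered on them. The edges of $B_{2k}(v)$ are outer. So a cube with a $k$-good center accounts for at most one such cluster, and any cube accounts for at most $(2k+1)^{d-1}$. By Lemma \ref{l:bulk}(a), the mean number of clusters in this group is at most $CAk^{1-d}\le CAR^{-1/2}$.

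Combining these bounds with \eqref{eq:jen} and \eqref{eq:lip} completes the proof.
\end{proof}

\section{Controlling the bad sites}\label{s:key}

In this section we fix $h\in[0,h_w)$ and prove a Peierls bound under $\Pr_N$. For a constant $C_0=C_0(d,\beta)$, to be taken large, set
\begin{align}\label{eq:par}
K=\lceil C_0/\gamma\rceil,\quad R=12K^{d+1},\quad n=\lceil3\beta R^{d-1}\rceil,\quad z_0=R+6Kn,\quad\theta=\frac{\gamma}{\gamma+4\beta}.
\end{align}
The words good and bad now mean $K$-good and $K$-bad. Let $\e=Ce^{-cK}$ be the bound in Lemma \ref{l:bulk}(a), and put $\eta=dK^{-d}$ and $\delta=e^{-2}3^{-d}$.

Since $\gamma\le2\beta$, we have $K\ge C_0/(2\beta)$ and $\theta K\ge C_0/(6\beta)$. We may therefore fix $C_0$, independently of $h$ and $\kappa$, so that $K\ge2$, Proposition \ref{p:dec} applies to $R$, and
\begin{gather}
2\beta\eta+R^{1-d}\log(4n^2+2)\le(6K)^{1-d},\qquad4\beta\eta+CR^{-1/2}\le\gamma/8,\label{eq:c1}\\
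R^{d-1}\e\le e^{-1},\qquad e\,\e^\theta\le\delta^{6^d}.\label{eq:c2}
\end{gather}
In \eqref{eq:c1}, $C$ is the constant of Proposition \ref{p:dec}. Once $C_0$ is fixed, we have
\begin{align}\label{eq:size}
K\le C/\gamma,\qquad K^2\le z_0\le C\gamma^{-d^2}.
\end{align}

Choose $h'$ with $\Delta(h')\ge\Delta(\infty)-\gamma/8$. By Lemma \ref{l:wall}, there is $L_0\ge4z_0$, depending on $h$ and $\kappa$, such that
\begin{align}\label{eq:gap}
\Delta_L(h')-\Delta_{L-1}(h)\ge\tfrac34\gamma\qquad\text{for all }L\ge L_0.
\end{align}
Call an edge \emph{central} if it lies within levels $\lb z_0-3K,L+1-z_0+3K\rb$.

\begin{proposition}\label{p:key}
Fix $L\ge L_0$. The following holds for all large $N\in2R\Z$. Let $\m E$ be a column event of width $R$ that depends only on central edges. Suppose that $q\le1$ bounds the conditional $\phi$-probability of $\m E\all$ given any configuration of the non-central edges. Then
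\[
\Pr_N(\m E\all)\le q^\theta\exp\big(A(6K)^{1-d}\big).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first classify the columns. The \emph{core} of level $t$ in the column at the origin is $\lb3K,R-3K\rb^{d-1}\times\{t\}$, and likewise in the other columns. A site that lies in no core is \emph{marginal}. Each level has at most $6(d-1)KA/R\le\eta A$ marginal sites. For $s\in\{\pm\}$, say that level $t$ is \emph{$s$-pure} in a column if every $K$-long site of its core has spin $s$.

Consider the two sets of levels
\[
\mathcal A=\{R+6Kj:0\le j<n\},\qquad\mathcal B=\{L+1-a:a\in\mathcal A\}.
\]
The sample space is covered by the following $4n^2+2$ column events.
\begin{itemize}
\item For $a\in\mathcal A$, $b\in\mathcal B$ and $s,s'\in\{\pm\}$: level $a$ is $s$-pure and level $b$ is $s'$-pure.
\item No level of $\mathcal A$ is pure for either sign.
\item No level of $\mathcal B$ is pure for either sign.
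\end{itemize}
By \eqref{eq:sub} and \eqref{eq:c1}, it suffices to prove that each of these events $\m A$ satisfies
\begin{align}\label{eq:goal}
\Pr_N(\m E\all\cap\m A\all)\le q^\theta e^{2\beta\eta A}.
\end{align}

\noindent\textbf{Step 2. Equal signs.}
Suppose $s=s'=-$. A site of level $a$ that is connected to $g_+$ is $K$-long and has spin $+1$. On $\m A\all$ it must be marginal. Let $Y$ be the set of edges going down from the marginal sites of level $a$. Then $\m A\all$ implies the event $\m G$ that no open path avoiding $Y$ joins $g_+$ to level $a$.

Let $\m D_a$ be the event that $g_+$ is not connected to level $a$. It is determined by non-central edges and is contained in $\m D$. Since $\m E\all\cap\m G$ does not depend on $Y$, \eqref{eq:close} gives
\[
\Pr_N(\m E\all\cap\m A\all)\le\frac{\phi(\m E\all\cap\m G)}{\phi(\m D)}
\le e^{2\beta\eta A}\,\frac{\phi(\m E\all\cap\m D_a)}{\phi(\m D)}
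\le e^{2\beta\eta A}\,q\,\frac{\phi(\m D_a)}{\phi(\m D)}\le qe^{2\beta\eta A}.
\]
This implies \eqref{eq:goal}. If $s=s'=+$, the same argument applies with $g_-$ and level $b$.

\smallskip\noindent\textbf{Step 3. Opposite signs.}
Suppose $s\ne s'$. We claim that
\begin{align}\label{eq:costly}
\Pr_N(\m A\all)\le e^{-\gamma A/2}.
\end{align}
Take an open path from level $a$ to level $b$ whose other vertices lie strictly between these levels. Its endpoints are $K$-long and have the same spin. On $\m A\all$ at least one of them is therefore marginal. Let $Y$ consist of the edges going up from the marginal sites of level $a$ and down from those of level $b$. Then $\m A\all$ implies that no open path avoiding $Y$ joins the two levels.

Let $\m S$ be the event that no open path at all joins the two levels. It depends only on the edges within levels $\lb a,b\rb$, and it is contained in $\m D$. By \eqref{eq:close}, Proposition \ref{p:dec} and \eqref{eq:D},
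\[
\Pr_N(\m A\all)\le e^{4\beta\eta A}\,\frac{\phi(\m S)}{\phi(\m D)}
\le e^{(4\beta\eta+CR^{-1/2})A}\,\frac{\phi_{h',L}(\m D)}{\phi_{h,L-1}(\m D)}.
\]
By \eqref{eq:c1} and \eqref{eq:gap}, the right-hand side is at most $\exp\big((\frac18\gamma-\frac34\gamma+o(1))A\big)$ as $N\to\infty$. This proves \eqref{eq:costly}.

\smallskip\noindent\textbf{Step 4. No pure level.}
We show that \eqref{eq:costly} also holds for the last two events. If all sites of a core are good, then by \eqref{eq:sign} they have a common sign, and the level is pure. So on $\m A\all$, each of $nAR^{1-d}$ specified cores contains a bad site. These cores are at mutual distance at least $6K$, so we may apply Lemma \ref{l:bulk}(a) to them one after another. By \eqref{eq:D} and \eqref{eq:c2},
\[
\Pr_N(\m A\all)\le e^{2\beta A}\,(R^{d-1}\e)^{nAR^{1-d}}\le e^{-\beta A}\le e^{-\gamma A/2}.
\]

\noindent\textbf{Step 5.}
For the events of Steps 3 and 4, we combine \eqref{eq:costly} with the bound $\Pr_N(\m E\all)\le qe^{2\beta A}$, which follows from \eqref{eq:D}. Since $2\beta\theta=(1-\theta)\gamma/2$,
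\[
\Pr_N(\m E\all\cap\m A\all)\le\big(qe^{2\beta A}\big)^\theta\big(e^{-\gamma A/2}\big)^{1-\theta}=q^\theta.
\]
Thus \eqref{eq:goal} holds in all cases.
\end{proof}

For $L\ge L_0$, let $\Pr$ be a subsequential local limit of $\Pr_N$ along $N\in2R\Z$. Its spins form a Gibbs state of the infinite film, and its edges are obtained from the spins by the Edwards--Sokal rule. Define the coarse lattice
\[
\Ls:=\{v\in K\Z^d:z_0\le v_d\le L+1-z_0\}.
\]

\begin{proposition}\label{p:peierls}
For every finite $W\subset\Ls$, we have $\Pr(\text{all sites of $W$ are bad})\le\delta^{|W|}$.
\end{proposition}

\begin{proof}
Choose $W'\subset W$ inside a single class modulo $6K\Z^d$, with $|W'|\ge6^{-d}|W|$. After a horizontal translation, $W'$ lies on the vertical axes of the columns of width $6K$.

Consider a column that contains $j\ge1$ sites of $W'$, and let $\m A$ be the column event that these sites are bad. Then $\m A\all$ requires $jA(6K)^{1-d}$ sites at mutual distance at least $6K$ to be bad. The cubes of radius $3K$ around these sites consist of central edges. Since $6K$ divides $R$, we can write $\m A\all=\m E\all$ for a column event $\m E$ of width $R$. By Lemma \ref{l:bulk}(a), Proposition \ref{p:key} applies with $q=\e^{jA(6K)^{1-d}}$. Hence, for large $N$,
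\[
\Pr_N(\m A\all)^{(6K)^{d-1}/A}\le e\,\e^{\theta j}\le(e\,\e^\theta)^j.
\]
By Theorem \ref{t:chess} and \eqref{eq:c2}, all sites of $W'$ are bad with $\Pr_N$-probability at most $(e\,\e^\theta)^{|W'|}\le\delta^{|W|}$. It remains to let $N\to\infty$.
\end{proof}

\section{Proof of main theorems}\label{s:main}

We first prove a local lemma. We then deduce the theorems from Proposition \ref{p:tech}, whose proof is given in Section \ref{s:tech}. Let
\[
\m P_k(x):=\{\sigma_x=+1\text{ and $x$ is $k$-long}\}.
\]
The conditional probability of $\m P_k(x)$ given the spins is an increasing function of the spins.

\subsection{A preparatory lemma}
The next lemma says that a region without long plus paths has the magnetization of the minus phase.

\begin{lemma}\label{l:local}
Let $\mu$ be an Ising measure that is Gibbs in $B_{4k}(x)$, with couplings $\beta$ and no field there. If $\mu(\m P_k(y))\le u$ for all $y\in B_{2k}(x)$, then
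\[
|\mu(\sigma_x)+m^*|\le C\big(k^du+e^{-ck}\big).
\]
\end{lemma}

\begin{proof}
If $x$ is not $k$-long, its cluster lies inside $B_k(x)$ and has a symmetric sign. Therefore
\[
\mu(\sigma_x)=-\mu(x\text{ is $k$-long})+2\mu(\m P_k(x)).
\]
Let $\mathcal C$ be the set of sites joined inside $B_{4k}(x)$ to a plus site of $\partial B_{4k}(x)$. It meets $B_{2k}(x)$ with probability at most $(4k+1)^du$.

Condition on $\mathcal C$ and on the spins of $\partial B_{4k}(x)$. The edges of $B_{4k}(x)$ that do not touch $\mathcal C$ then have a random-cluster law, wired on the minus boundary sites. If $\mathcal C$ misses $B_{2k}(x)$, the law on $B_{2k}(x)$ is a mixture of the measures $\phi^\xi_{B_{2k}(x)}$. By Lemma \ref{l:bulk}(b) and Theorem \ref{t:in}(c), the conditional probability that $x$ is $k$-long is then within $Ce^{-ck}$ of $m^*$.
\end{proof}

\subsection{Proof of Theorems \ref{t:layer}, \ref{t:bulk} and \ref{t:film}}
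Let $\rho(x)=x_d$ in the half-space, and let $\rho(x)=\min(x_d,L+1-x_d)$ in the film. For $h<h_w$, we keep the parameters of Section \ref{s:key}.

\begin{proposition}\label{p:tech}
Let $h\in[0,h_w)$ and $L\ge L_0$. Let $\mu$ be any of $\mu^-_{\Lambda,h}$, $\mu^-_h$, $\nu^-_{\Lambda,L}$ and $\nu_L^-$. If $k\ge1$ and $\rho(x)\ge z_0+k+K$, then
\[
\mu(\m P_k(x))\le Ce^{-k/K}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:layer}]
Let $x_d\ge4z_0$ and $k=\lfloor x_d/2\rfloor$. The event $\{x\in\mathcal W\}$ is contained in $\m P_k(x)$. The claim follows from Proposition \ref{p:tech} and \eqref{eq:size}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bulk}]
Let $x_d\ge6z_0$, $k=\lfloor x_d/20\rfloor$ and $\Lambda=B_{\lfloor3x_d/4\rfloor}(x)$. Take $y$ with $\|y-x\|_\infty\le x_d/2$. Then $B_{4k}(y)\subset\Lambda$, and every site of $B_{2k}(y)$ has height at least $\frac25x_d\ge z_0+k+K$. By Lemma \ref{l:local} and Proposition \ref{p:tech}, both $\mu=\mu_h^-$ and $\mu=\mu^-_{\Lambda,h}$ satisfy
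\begin{align}\label{eq:mag}
|\mu(\sigma_y)+m^*|\le Cx_d^{\,d}\,e^{-cx_d/K}.
\end{align}
The cube $\Lambda$ does not meet level $1$. So, on $\Lambda$, the measure $\mu^-_{\Lambda,h}$ is dominated by both $\mu_h^-$ and $\mu^-$. In a monotone coupling, the probability of a disagreement at $y$ is half the difference of the magnetizations at $y$. Summing \eqref{eq:mag} over $y$ bounds the required total variation distance by $Cx_d^{\,2d}e^{-cx_d/K}$.

By \eqref{eq:size} we have $x_d/K\ge\sqrt{x_d}$, so the polynomial factor can be absorbed. This gives the bound $Ce^{-c\gamma x_d}$. For \eqref{eq:ads}, bound each term with $z<6z_0$ by $2$, and sum the exponential bound over the other terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:film}]
We use the identity
\begin{align}\label{eq:ML}
m^*L-M_L=\sum_{z=1}^L\big(\nu_L^-(\sigma_{ze_d})+m^*\big).
\end{align}

(a) Let $L\ge L_0$ and $\rho(x)\ge6z_0$. Apply Lemma \ref{l:local} and Proposition \ref{p:tech} with $k=\lfloor\rho(x)/20\rfloor$. As in the previous proof, this gives $|\nu_L^-(\sigma_x)+m^*|\le Ce^{-c\gamma\rho(x)}$. So \eqref{eq:ML} is at most $24z_0+C/\gamma\le C\gamma^{-d^2}$ in absolute value.

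(b) Let $\rho(x)\ge4$ and $k=\lfloor\rho(x)/2\rfloor-1$. Setting the spins of $\partial B_{2k}(x)$ to $-1$ can only lower the magnetization at $x$. By Lemma \ref{l:bulk}(b) and Theorem \ref{t:in}(c),
\[
\nu_L^-(\sigma_x)\ge-\phi^{\mathrm{wired}}_{B_{2k}}(0\leftrightarrow\partial B_k)\ge-m^*-Ce^{-ck}.
\]
Hence the negative terms in \eqref{eq:ML} add up to at least $-C$.

For finite $\Lambda\subset\Hs$ and all large $L$, the measure $\nu_L^-$ dominates $\mu^-_{\Lambda,h}$ on $\Lambda$. Since $h>h_w$, it follows that for each fixed $z$,
\[
\liminf_{L\to\infty}\nu_L^-(\sigma_{ze_d})\ge\mu_h^-(\sigma_{ze_d})=\mu_h^+(\sigma_{ze_d})\ge0.
\]
Thus the limit inferior of \eqref{eq:ML} is at least $jm^*-C$ for every $j\ge1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:tech}}\label{s:tech}
We may assume $k\ge2K$, since the bound is otherwise trivial.

\smallskip\noindent\textbf{Step 1. The sign of the film.}
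We regard $\Ls$ as a lattice in which $v$ is adjacent to $v\pm Ke_i$. By Proposition \ref{p:peierls} and Lemma \ref{l:a2}, the good sites of $\Ls$ have $\Pr$-almost surely a unique infinite component $\mathcal G$. By \eqref{eq:sign}, its sites have a common sign $S$.

The event $\{S=s\}$ says that there is an infinite self-avoiding path of good sites of sign $s$. It is unaffected by changing finitely many spins and edges. We may assume that
\[
\Pr(S=-)\ge\tfrac12.
\]
Indeed, otherwise the argument below proves the proposition for the film with plus and minus exchanged. The two statements are equivalent by the up-down symmetry of the film.

\smallskip\noindent\textbf{Step 2. Long plus paths.}
Suppose that $S=-$ and that $\m P_k(x)$ occurs. Take an open path from $x$ to $\partial B_k(x)$ inside $B_k(x)$. All its sites have spin $+1$, and they are $K$-long because $k\ge2K$.

Let $X$ be the set of $v\in K\Z^d$ such that $B_K(v)$ meets this path. Since $\rho(x)\ge z_0+k+K$, we have $X\subset\Ls$. The coarse sites within distance $K$ of a given point form a rectangular box, and the boxes of two adjacent points intersect. Hence $X$ is connected. It contains a fixed coarse site nearest to $x$, and its diameter in coarse units is at least $k/K-1$.

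Every good site of $X$ has sign $+$, so $X$ is disjoint from $\mathcal G$. Lemma \ref{l:a2} gives
\begin{align}\label{eq:cond}
\Pr(\m P_k(x)\mid S=-)\le Ce^{-k/K}.
\end{align}

\noindent\textbf{Step 3. The Gibbs property.}
Let $\Lambda$ be a finite subset of the film that contains $B_k(x)$. Let $\mathcal F$ be generated by the spins outside $\Lambda$ and the edges with no endpoint in $\Lambda$. Given $\mathcal F$, the spins in $\Lambda$ have a Gibbs distribution, which dominates $\nu^-_{\Lambda,L}$. Therefore
\[
\nu^-_{\Lambda,L}(\m P_k(x))\le\Pr(\m P_k(x)\mid\mathcal F)\qquad\text{almost surely.}
\]
By Step 1 we have $\{S=-\}\in\mathcal F$. Averaging over this event and using \eqref{eq:cond} proves the bound for $\nu^-_{\Lambda,L}$. The left-hand side increases with $\Lambda$. So the bound holds for every finite $\Lambda$, and also for $\nu_L^-$.

Finally, let $\Lambda\subset\Hs$ be finite and let $x_d\ge z_0+k+K$. For all large $L$, we have $\mu^-_{\Lambda,h}(\m P_k(x))=\nu^-_{\Lambda,L}(\m P_k(x))$ and $\rho(x)=x_d$. Our bound does not depend on $L$, so it holds for $\mu^-_{\Lambda,h}$. Letting $\Lambda\uparrow\Hs$ gives it for $\mu_h^-$. \qed

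\appendix

\section{Sparse bad sets in a slab}\label{s:app}

Let $\Ls=\Z^{d-1}\times I$, where $I$ is a nonempty finite interval of integers and $d\ge3$. Suppose each site is either good or bad. Connectivity refers to nearest neighbors, with one exception: a \emph{bad component} is a component of the bad sites in which sites at $\ell^\infty$ distance $1$ count as adjacent. The \emph{hull} of a finite set is the smallest rectangular box containing it. Since $d\ge3$, the complement of a hull in $\Ls$ is connected. The first lemma uses the standard parity argument of \cite{Tim13}.

\begin{lemma}\label{l:a1}
Suppose that all bad components are finite. Let $U\subset\Ls$ be such that every edge between $U$ and its complement has a bad endpoint. If $X\subset U$ and $Y\subset\Ls\setminus U$ are nonempty and connected, then $X$ or $Y$ lies in the hull of a bad component.
\end{lemma}

\begin{proof}
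Let $\Gamma$ be the set of edges between $U$ and its complement. For a bad component $T$, let $\Gamma_T$ consist of the edges of $\Gamma$ with an endpoint in $T$. These sets partition $\Gamma$.

A unit square contains an even number of edges of $\Gamma$. Its bad corners belong to one bad component, so it contains an even number of edges of each $\Gamma_T$. Unit squares generate the cycles of $\Ls$ modulo $2$. Hence every closed path crosses each $\Gamma_T$ an even number of times.

A path from $X$ to $Y$ crosses $\Gamma$ an odd number of times, so it crosses some $\Gamma_T$ an odd number of times. Suppose that both $X$ and $Y$ had a point outside the hull of $T$. We could then close up the path by moving inside $Y$, then outside the hull, and then inside $X$. None of these moves uses an edge of $\Gamma_T$, which is a contradiction.
\end{proof}

\begin{lemma}\label{l:a2}
Suppose that the bad set is random, and that each finite $W\subset\Ls$ is entirely bad with probability at most $\delta^{|W|}$, where $\delta=e^{-2}3^{-d}$. Then almost surely the good sites have a unique infinite component $\mathcal G$. Moreover, for all $v\in\Ls$ and $r\ge0$,
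\[
\Pr(v\text{ lies in a connected set of diameter at least $r$ that is disjoint from }\mathcal G)\le Ce^{-r}.
\]
\end{lemma}

\begin{proof}
From a given site there are at most $3^{dt}$ self-avoiding paths with $t$ steps of $\ell^\infty$ length $1$. The probability that one of them is entirely bad is at most $e^{-2t}$. So all bad components are almost surely finite. A bad component of diameter $t$ whose hull contains $v$ includes such a path, starting within distance $t$ of $v$. Hence
\begin{align}\label{eq:hull}
\Pr(v\text{ lies in the hull of a bad component of diameter}\ge r)\le\sum_{t\ge r}(2t+1)^de^{-2t}\le Ce^{-r}.
\end{align}

Suppose that all good components are finite. Let $X\ni v$ be a finite box, and let $U$ be the union of $X$ and the good components that meet it. Apply Lemma \ref{l:a1} with $Y$ an infinite ray outside $U$. It shows that $X$ lies in the hull of a bad component. Since $X$ can be arbitrarily large, this situation has probability zero by \eqref{eq:hull}.

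Two infinite good components would contradict Lemma \ref{l:a1}, with $X=U$ equal to one of them and $Y$ equal to the other. So $\mathcal G$ exists and is unique.

Finally, apply Lemma \ref{l:a1} with $U=\Ls\setminus\mathcal G$ and $Y=\mathcal G$. Every connected set disjoint from $\mathcal G$ lies in the hull of a bad component, and \eqref{eq:hull} gives the bound.
\end{proof}

\end{document}
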